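\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Extinction of the Minority Phase]{Mean Curvature Flow and Median Filters Remove Noise: Extinction of the Minority Phase in Every Dimension}
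\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We start level-set mean curvature flow from a symmetric random field, such as interpolated independent pixels or the Bargmann--Fock field, and prove that it converges almost surely to the median of the field, in every dimension. Geometrically, an excursion set with volume fraction below $1/2$ leaves every bounded region for good, however small the bias. This settles the counterpart for mean curvature flow of the $p_c=1/2$ conjecture for the zero-temperature Ising model, and it shows that the flow recovers an image from its noisy version. For the discrete and the continuous-time median filter with a fixed Gaussian stencil we obtain convergence in probability. The main proof combines a decay estimate for the gradient along curved level sets with a hypercontractive estimate which rules out straight ones.

\medskip
\noindent\textbf{Mathematical Subject Classification (MSC2020)}: 53E10, 35R60 (Primary); 35D40, 60K35, 94A08 (Secondary).
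\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Median filters are used to remove noise, but the theory of their dynamics concerns clean images. For vanishing stencil size the iterated filter converges to level-set mean curvature flow~\cite{Oberman,EGL}. Kr\"amer and Laux~\cite{KL} recently introduced a continuous-time version and showed that, for well-prepared images, its total variation energy converges as well. The statistical analysis in~\cite{ACD} treats one or two passes of the filter. Here we ask what the long-time dynamics does to the noise itself.

\medskip

The flow moves each level set on its own, so there is no averaging to which a law of large numbers could be applied. It also has many stationary states, for instance periodic minimal surfaces. In the plane, percolation theory gives the answer for standard fields: away from the median, the minority phase has only bounded components~\cite{RV,MRV}, and these shrink to points. This fails in dimensions $d\geq3$, where both phases percolate for a whole interval of levels~\cite{DRRV}. One has to show that an infinite sponge which fills $49\%$ of space dissolves, while its complement does not.

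\medskip

In physics this is the off-critical quench of a non-conserved order parameter. The disappearance of the minority phase is predicted by approximate theories going back to Ohta, Jasnow, and Kawasaki~\cite{OJK}, see~\cite{Bray}. Hairer, L\^e, and Rosati~\cite{HLR} derived mean curvature flow with Bargmann--Fock initial data from the Allen--Cahn equation with small random data. Energy methods in the style of Kohn and Otto~\cite{KO} can show that a system does not coarsen too fast. Because of the stationary states, they cannot show that it coarsens at all.

\medskip

The lattice version is a well-known conjecture: the zero-temperature Ising model on $\Z^d$, $d\geq2$, started from independent spins with any bias, should fixate in the majority phase. Fontes, Schonmann, and Sidoravicius~\cite{FSS} proved this for a strong bias, and Morris~\cite{Morris} showed that the critical density tends to $1/2$ as $d\to\infty$. Coupling all densities turns this model into a random median filter, cf.~\cite{DS}.

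\medskip

Our main result proves the corresponding statement for mean curvature flow, for every bias and in every dimension. To our knowledge it was not known for any nontrivial random field of this kind in dimension $d\geq3$. The proof passes through all singularities and needs neither regularity theory nor positive correlations. A second result shows that the median filter with a fixed stencil, and with it the thresholding scheme~\cite{MBO}, does not get stuck either. We do not treat the lattice model or the critical volume fraction $1/2$ itself, and our rate of convergence is unlikely to be optimal.

\medskip

Several tools are borrowed. As in the strong convergence results of Evans and Spruck~\cite{ESIV} and of~\cite{KL}, we monitor an integral over all level sets at once. Ours comes from the gradient function of Ecker and Huisken~\cite{EH}, and its dissipation is the second fundamental form, as in the stability inequality of Sternberg and Zumbrun~\cite{SZ}. The concentration estimate is Talagrand's~\cite{Talagrand}, in the semigroup form of~\cite{CEL}, combined with the averaging trick of Benjamini, Kalai, and Schramm~\cite{BKS}; see also~\cite{BR}. Such estimates were applied to crossing levels of planar Gaussian fields in~\cite{MRV}, and sharp thresholds to majority dynamics on finite graphs in~\cite{MNT}. What is new is the link between the two sides: planar crossing estimates, applied to slices of the evolving solution, give a spectral gap on its level sets.

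\section{Main Results}\label{sec:main}

Throughout, $d\geq2$ and $B_R\subset\R^d$ is the open ball of radius $R$ around the origin. We consider viscosity solutions~\cite{ESI,CGG} of
\begin{equation}\label{eq:mcf}
\partial_t u=|\nabla u|\,\nabla\cdot\Big(\frac{\nabla u}{|\nabla u|}\Big)\quad\text{in }\R^d\times(0,\infty),\qquad u(\cdot,0)=u_0.
\end{equation}
The set $\{u(\cdot,t)\geq s\}$ is the level-set flow of $\{u_0\geq s\}$.

The randomness is generated by independent standard Gaussians $\xi=(\xi_{k,i})_{k\in\Z^d,i\in\N}$, where we think of $\xi_k=(\xi_{k,i})_i$ as belonging to the pixel $k$. We write $(\tau_v\xi)_k=\xi_{k+v}$. A \emph{perturbation} is a deterministic array $\eta$ with finitely many nonzero entries, and $\|\eta\|:=\max_k|\eta_k|$, with $|\cdot|$ the Euclidean norm.

\begin{definition}\label{def:noise}
A \emph{noise} is a measurable map $\xi\mapsto u_0=u_0^\xi\in C(\R^d;[-1,1])$ with the following properties.
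\begin{itemize}
\item[(N1)] For every $v\in\Z^d$, almost surely $u_0^{\tau_v\xi}=u_0^\xi(\cdot+v)$.
\item[(N2)] There is $L\geq1$ such that for every perturbation $\eta$, almost surely $\|u_0^{\xi+\eta}-u_0^\xi\|_\infty\leq L\|\eta\|$.
\item[(N3)] The Lipschitz constant of $u_0$ on $[0,1]^d$ has finite moments of all orders.
\item[(N4)] The fields $u_0$ and $-u_0$ have the same law.
\end{itemize}
The noise is \emph{cubic} if its law is invariant under the quarter turns $(x_j,x_k)\mapsto(-x_k,x_j)$, $j\neq k$.
\end{definition}

Examples are the multilinear interpolation of independent uniformly distributed pixel values, and $\tanh f$ for the Bargmann--Fock field $f$, see Section~\ref{sec:initial}. The function $\tanh$ only relabels the level sets. For a noise, \eqref{eq:mcf} almost surely has a unique bounded continuous solution, see Section~\ref{sec:existence}.

\begin{theorem}[Convergence to the Median]\label{thm:main}
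Let $u$ be the solution of~\eqref{eq:mcf} starting from a cubic noise. There are constants $c,C>0$ such that for all $t\geq3$ and $\delta>0$
\begin{equation}\label{eq:main}
\PP\Big(\sup_{|x|<\sqrt t\log t}|u(x,t)|>\delta\Big)\leq C(\log t)^{3d}\,e^{-c\delta\sqrt{\log t}}.
\end{equation}
Moreover, almost surely, for all sufficiently large $t$,
\begin{equation}\label{eq:as}
\sup_{|x|\leq\sqrt t}|u(x,t)|\leq C\,\frac{\log\log t}{\sqrt{\log t}}.
\end{equation}
\end{theorem}

In terms of sets, \eqref{eq:as} immediately gives the following.

\begin{corollary}[Extinction of the Minority Phase]
Let $u_0$ be a cubic noise. Almost surely, for every $s>0$ and all sufficiently large $t$, the level-set flow of $\{u_0\geq s\}$ at time $t$ is disjoint from $B_{\sqrt t}$, and that of $\{u_0\geq-s\}$ contains $B_{\sqrt t}$.
\end{corollary}

For a Gaussian field, the excursion sets take every volume fraction $p\in(0,1)$. They die out if $p<1/2$ and take over if $p>1/2$.

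Theorem~\ref{thm:main} also shows that the flow removes noise from an image before it distorts the image.

\begin{corollary}[Denoising]\label{cor:denoise}
Let $u_0$ be a cubic noise and let $g\colon\R^d\to\R$ be bounded and Lipschitz. Let $u_\kappa$ solve~\eqref{eq:mcf} with initial datum $g+u_0(\cdot/\kappa)$. If $t_\kappa/\kappa^2\to\infty$ and $t_\kappa\leq\kappa^{3/2}$, then
\[
\lim_{\kappa\downarrow0}\ \sup_{x\in\R^d}\E\,|u_\kappa(x,t_\kappa)-g(x)|=0 .
\]
\end{corollary}

Now fix $h>0$ and let $G_h$ be the heat kernel at time $h$. For bounded continuous $v$, let $\med_hv(x)$ be the unique minimizer of $s\mapsto\int G_h(x-y)|s-v(y)|\,dy$. The classical median filter and the continuous-time filter of~\cite{KL} are
\begin{equation}\label{eq:filters}
u(\cdot,t+h)=\med_hu(\cdot,t)\quad(t=0,h,2h,\dots)\qquad\text{and}\qquad\partial_tu=\frac{\med_hu-u}{h}.
\end{equation}

\begin{theorem}[Fixed Stencil]\label{thm:filter}
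Let $u_0$ be a noise, not necessarily cubic, with $\Lip u_0\leq L$ almost surely. Let $u$ be generated from $u_0$ by either filter in~\eqref{eq:filters}. Then for every $R>0$
\[
\lim_{t\to\infty}\E\sup_{B_R}|u(\cdot,t)|=0 .
\]
\end{theorem}

The classical filter performs thresholding on each super-level set~\cite{EGL}. Hence, for every time step $h$ and every $s>0$, the volume fraction of the thresholding evolution of $\{u_0>s\}$ tends to zero. The symmetry (N4) only serves to identify the limit. Without it, \eqref{eq:main} and Theorem~\ref{thm:filter} hold for $u-\E u(0,t)$ in place of $u$.

Section~\ref{sec:idea} explains the argument informally, and Section~\ref{sec:existence} provides well-posedness. The deterministic and the probabilistic estimate are proved in Sections~\ref{sec:decay} and~\ref{sec:crossing} and combined in Section~\ref{sec:proof}. Section~\ref{sec:filter} contains the proof of Theorem~\ref{thm:filter}, and Section~\ref{sec:initial} the examples. The constants $c,C>0$ change from line to line. They depend only on $d$ in deterministic statements, and also on the noise otherwise.

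\section{Idea of Proof}\label{sec:idea}

Suppose that $u$ is smooth and ignore spatial cut-offs. Let $A$, $H$ and $\nabla^\Sigma$ be the second fundamental form, mean curvature and tangential gradient of the level sets. For any function $\psi$ of the level one computes
\begin{equation}\label{eq:formal}
\frac{d}{dt}\int\psi(u)^2|\nabla u|^2\,dx=-\int\psi(u)^2|\nabla u|^2\Big(|A|^2+H^2+2\big|\nabla^\Sigma\log|\nabla u|\big|^2\Big)dx .
\end{equation}
Thus curvature drives neighboring level sets apart, even if $H=0$. If all level sets in an interval $I$ are curved at the scale $\ell$, the Dirichlet energy of these levels decays like $e^{-ct/\ell^2}$. For $\ell\sim\sqrt t/\log t$ this beats every power of $t$, and then a Lipschitz function cannot pass through $I$ within a ball of polynomial size.

So we have to exclude flat pieces of level sets. A flat piece at level $s$ leaves a long and almost straight curve in a two-dimensional slice. This curve crosses a thin rectangle within $\{u\geq s\}$, and it also crosses it within $\{u\leq s\}$. Let $X^+$ be the highest level at which a crossing of the first kind exists, and $X^-$ the lowest level for the second kind. Then $X^-\leq s\leq X^+$. On the other hand, crossings of two perpendicular rectangles intersect, so that $\E X^+\leq\E X^-$ by symmetry. If $X^\pm$ are close to their means, straight curves can therefore only occur in a narrow window of levels.

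The concentration of $X^\pm$ requires only the comparison principle. It implies that the influences of all pixels on $X^\pm$ sum to at most $L$, uniformly in time. After averaging over $N$ shifts of the rectangle, each single influence is at most $L/N$, and hypercontractivity gives fluctuations of size $(\log N)^{-1/2}$.

The resulting probability bounds are weak, so that we can control only most slices, not all of them. A Sobolev inequality across the slices shows that this is enough.

\section{Existence, Uniqueness, and Locality of the Flow}\label{sec:existence}

We use the definition of~\cite{ESI}. The right-hand side of~\eqref{eq:mcf} is $\tr((\mathrm{Id}-n\otimes n)\nabla^2u)$ with $n=\nabla u/|\nabla u|$, and where the gradient of a test function vanishes, the inequality is required for some $|n|\leq1$. The equation is invariant under isometries, parabolic scaling, $u\mapsto-u$, and continuous relabeling of the levels. Gaussian fields are not globally Lipschitz, so we need a local form of the comparison principle.

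\begin{lemma}[Local Comparison]\label{lem:local}
Let $u,v\colon\R^d\times[0,\infty)\to[-1,1]$ be a continuous sub- and super-solution, respectively. Let $M,b\geq0$ and $0<\alpha\leq R/2$. If
\[
u(x,0)\leq v(y,0)+M|x-y|+b\quad\text{for all }x,y\in B_{3R},
\]
then $u\leq v+b+2M\alpha+Ct\,\alpha^{-4/3}R^{-2/3}$ in $B_R\times[0,\infty)$.
\end{lemma}

\begin{proof}
Take a smooth $w\geq0$ with $w=0$ in $B_R$, $w=3$ outside $B_{2R}$, and $R|\nabla w|+R^2|\nabla^2w|\leq C$. For $\theta>0$ let
\[
\Phi(x,y,t):=u(x,t)-v(y,t)-\alpha^{-4}|x-y|^4-w(x)-\theta t .
\]
Suppose $\sup\Phi>b+2M\alpha$. Then the supremum is attained at a point with $|x|\leq2R$ and $|z|\leq2^{1/4}\alpha$, where $z:=x-y$. By assumption, $t>0$ there.

Put $p:=4\alpha^{-4}|z|^2z$. By~\cite[Theorem 8.3]{CIL} there are symmetric matrices $X,Y$ such that $q\cdot Xq-q'\cdot Yq'\leq C\alpha^{-4}|z|^2|q-q'|^2$ for all $q,q'\in\R^d$, and
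\[
\theta\leq\tr\big(S_1^2(X+\nabla^2w)\big)-\tr(S_2^2Y).
\]
Here $S_i=(\mathrm{Id}-n_i\otimes n_i)^{1/2}$, and $n_1,n_2$ are the vectors associated with the gradients $p+\nabla w$ and $p$. Hence
\[
\theta\leq CR^{-2}+C\alpha^{-4}|z|^2|S_1-S_2|^2 .
\]
The last term vanishes if $z=0$. Otherwise we use $|S_1-S_2|\leq C\min\{1,|\nabla w|/|p|\}\leq C(R|p|)^{-1/3}$. In both cases $\theta\leq C\alpha^{-4/3}R^{-2/3}$. For any larger $\theta$ we thus have $\sup\Phi\leq b+2M\alpha$, and the claim follows by taking $x=y$.
\end{proof}

Let first $u_0$ be Lipschitz with $|u_0|\leq1$. Following~\cite[Section 4]{ESI}, consider
\begin{equation}\label{eq:eps}
\partial_tu^\eps=\Delta u^\eps-\frac{\nabla u^\eps\cdot\nabla^2u^\eps\nabla u^\eps}{\eps^2+|\nabla u^\eps|^2},\qquad u^\eps(\cdot,0)=u_0,
\end{equation}
which says that the graph of $u^\eps/\eps$ moves by mean curvature. By~\cite{EH} there is a solution which is smooth for $t>0$ and satisfies $|u^\eps|\leq1$ and $|\nabla u^\eps|\leq\Lip u_0$. The diffusion matrix lies between $0$ and $\mathrm{Id}$, so these solutions are also equicontinuous in time. Their limit points solve~\eqref{eq:mcf}. By Lemma~\ref{lem:local} the limit $u$ is unique, so $u^\eps\to u$ locally uniformly.

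Now let $u_0$ be a noise. By (N1), (N3) and a union bound, for every $\gamma>0$ and $R\geq2$,
\begin{equation}\label{eq:lip}
\PP\big(\Lip(u_0;B_{3R})>R^\gamma\big)\leq C_\gamma R^{-1}.
\end{equation}
In particular, almost surely $\Lip(u_0;B_{3R})\leq R^{1/4}$ for all large $R$. Let $u_{[R]}$ be the solution whose initial datum is $u_0$ composed with the projection onto $\overline{B}_{3R}$. Lemma~\ref{lem:local} with $\alpha=R^{-1/3}$ shows that $u_{[R]}$ converges locally uniformly to a solution $u$, and that
\begin{equation}\label{eq:trunc}
|u-u_{[R]}|\leq C(1+t)R^{-1/12}\ \text{ in }B_R\times[0,\infty)\qquad\text{if }\Lip(u_0;B_{3R})\leq R^{1/4}.
\end{equation}
The same lemma shows that $u$ is the only bounded continuous solution, that it is measurable in $\xi$, and that it depends on $u_0$ as a contraction in the supremum norm. Consequently $u(\cdot,t)$ inherits (N1), (N2), (N4) and the cubic symmetry, with the same constant $L$ for all $t$.

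\section{Decay of the Gradient along Bent Level Sets}\label{sec:decay}

This section is deterministic. A \emph{coordinate plane} is an affine plane $\Pi\subset\R^d$ parallel to two coordinate vectors. The planes of a given direction are parametrized by $\R^{d-2}$, and fractions of planes refer to Lebesgue measure in this parameter. For $d=2$ there is only one plane. Fix a length $\ell$ and divide $\R^d$ into the closed cubes of the grid $\ell\Z^d$.

\begin{definition}
A \emph{straight arc} is a smooth curve in a coordinate plane with length $\ell$ and total curvature at most $1/100$. Given $\beta\in(0,1)$, a hypersurface $\Sigma$ is \emph{bent} in a cube $Q$ if the following holds for each direction. Among the planes $\Pi$ of that direction which meet $Q$, those for which $\Sigma\cap\Pi$ contains a straight arc meeting $Q$ form a fraction at most $\beta$.
\end{definition}

\begin{lemma}[Poincar\'e Inequality]\label{lem:poincare}
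There is $\beta=\beta(d)\in(0,1)$ with the following property. Let $\Sigma$ be a regular level set of a smooth function on $\R^d$, and let $g\geq0$ be a compactly supported Lipschitz function on $\Sigma$. If $\Sigma$ is bent in every cube that meets the support of $g$, then
\begin{equation}\label{eq:poincare}
\int_\Sigma g\,d\HH^{d-1}\leq C\ell\int_\Sigma\big(|\nabla^\Sigma g|+|A_\Sigma|\,g\big)\,d\HH^{d-1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1 -- Fixing a Direction:} Let $\nu$ be the unit normal. Take a smooth partition of unity $\theta_1,\dots,\theta_d$ on the sphere with $\theta_k$ supported in $\{|\nu_k|\geq1/(2\sqrt d)\}$. Since $|\nabla^\Sigma(g\,\theta_k(\nu))|\leq|\nabla^\Sigma g|+C|A_\Sigma|g$, we may assume that $|\nu_d|\geq c$ on the support of $g$.

We slice with the planes $\Pi$ parallel to $e_1$ and $e_d$. By Sard's theorem, almost every slice $\Sigma\cap\Pi$ is a union of complete smooth curves. On the support of $g$, their curvature $\varkappa$ satisfies $|\varkappa|\leq C|A_\Sigma|$, and the coarea factor of the slicing lies in $[c,1]$. Fix a cube $Q$ meeting the support of $g$, and let $3Q$ be the concentric cube of side $3\ell$. Call $\Pi$ good if $\Sigma\cap\Pi$ contains no straight arc meeting $Q$.

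\emph{Step 2 -- Good Planes:} For a good plane and $p\in\Sigma\cap\Pi\cap Q$, let $\Gamma_p$ be the arc of the slice of length $\ell$ centered at $p$. If the component of $p$ is a short closed curve, we run through it repeatedly. The total curvature of $\Gamma_p$ exceeds $1/100$, so $\min_{\Gamma_p}g\leq100\int_{\Gamma_p}|\varkappa|g$. Therefore
\[
g(p)\leq C\int_{\Gamma_p}\big(|\nabla^\Sigma g|+|A_\Sigma|g\big).
\]
We integrate over $p$ and then over the good planes. Their contribution to $\int_{\Sigma\cap Q}g$ is at most $C\ell\int_{\Sigma\cap3Q}(|\nabla^\Sigma g|+|A_\Sigma|g)$.

\emph{Step 3 -- Bad Planes:} For $d=2$ there are none, so let $d\geq3$. Take a cut-off $\chi$ with $\one_Q\leq\chi\leq\one_{3Q}$ and $|\nabla\chi|\leq C/\ell$. For $x'\in\R^{d-1}$ put
\[
N(x'):=\sum_{x_d:\,(x',x_d)\in\Sigma}(\chi g)(x',x_d).
\]
As $|\nu_d|\geq c$ on the support of $g$, the function $N$ is Lipschitz with compact support, and
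\[
\int|\nabla N|\,dx'\leq C\int_{\Sigma\cap3Q}\big(|\nabla^\Sigma g|+\ell^{-1}g\big).
\]
The points of $Q$ on bad planes project to a set $Z\subset\R^{d-1}$ with $|Z|\leq\beta\ell^{d-1}$. By the inequalities of H\"older and Sobolev, their contribution to $\int_{\Sigma\cap Q}g$ is at most
\[
C\int_ZN\,dx'\leq C|Z|^{\frac1{d-1}}\int|\nabla N|\,dx'\leq C\beta^{\frac1{d-1}}\int_{\Sigma\cap3Q}\big(\ell|\nabla^\Sigma g|+g\big).
\]

\emph{Step 4 -- Conclusion:} We sum over $Q$. The cubes $3Q$ have bounded overlap, so for small $\beta$ the term $C\beta^{1/(d-1)}\int_\Sigma g$ can be absorbed.
\end{proof}

We fix this $\beta$. For a large time $T$ we choose the scales
\begin{equation}\label{eq:scales}
r:=\Big\lfloor\frac{\sqrt T}{\log T}\Big\rfloor,\qquad\ell:=100\,r,\qquad\rho:=\sqrt T\log T,\qquad\lambda:=\sqrt T\log^2T .
\end{equation}
Let $\mathcal Q$ be the set of cubes meeting $\overline B_\lambda$. It has at most $C(\log T)^{3d}$ elements.

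\begin{proposition}[Bent Levels Are Not Crossed]\label{prop:decay}
Let $T\geq T_0(d)$, and let $u,u^\eps$ solve~\eqref{eq:mcf} and~\eqref{eq:eps} with $|u_0|\leq1$ and $\Lip u_0\leq T^6$. Let $I$ be a bounded open interval with $|I|\geq1/T$, and let $\mathcal T\subset(0,T)$ be measurable with $|\mathcal T|\geq T/2$. Assume that for all small $\eps$, all $t\in\mathcal T$ and all regular values $s\in I$, the set $\{u^\eps(\cdot,t)=s\}$ is bent in every $Q\in\mathcal Q$. Then the range of $u(\cdot,T)$ on $B_\rho$ does not contain $I$.
\end{proposition}

\begin{proof}
Below, $o(1)$ denotes terms which vanish as $\eps\downarrow0$, uniformly in $t\in(0,T]$.

\emph{Step 1 -- The Dissipation Inequality:} Let $M_t\subset\R^{d+1}$ be the graph of $u^\eps(\cdot,t)/\eps$. Its gradient, Laplacian, second fundamental form and mean curvature vector are denoted by $\nabla^M$, $\Delta^M$, $A$ and $\vec H$. Put $W:=(\eps^2+|\nabla u^\eps|^2)^{1/2}\leq2T^6$. The measure $\mu_t:=\eps\HH^d\llcorner M_t$ projects to $W\,dx$. Since $W/\eps$ is the gradient function of the graph, along the normal motion we have~\cite[Lemma 3.1]{EH}
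\[
(\partial_t-\Delta^M)W=-|A|^2W-2W^{-1}|\nabla^MW|^2 .
\]
Choose $\psi\in C_c^\infty(I;[0,1])$ with $\int\psi\geq1/(2T)$, and set
\[
\zeta(x):=\big(e^{-|x|/\sqrt T}-e^{-\log^2T}\big)_+,\qquad\varphi(x,x_{d+1}):=\zeta(x)\psi(\eps x_{d+1}),\qquad f:=\varphi\sqrt W .
\]
The support of $\zeta$ is $\overline B_\lambda$. We study
\[
J(t):=\int f^2\,d\mu_t=\int\zeta^2\psi(u^\eps)^2W^2\,dx,\qquad\mathcal S(t):=\int\big(|\nabla^Mf|^2+|A|^2f^2\big)\,d\mu_t .
\]
Let $D$ be the gradient in $\R^{d+1}$. If $\zeta$ were smooth, an integration by parts and Young's inequality would give
\begin{align*}
J'&=\int\varphi^2\Big(\Delta^MW-|A|^2W-2\frac{|\nabla^MW|^2}W-|\vec H|^2W\Big)+2W\varphi\,D\varphi\cdot\vec H\;d\mu_t\\
&\leq\int-\varphi^2\Big(|A|^2W+\frac{|\nabla^MW|^2}{W}\Big)+W|D\varphi|^2\;d\mu_t
\;\leq\;-\mathcal S+3\int W|D\varphi|^2\,d\mu_t .
\end{align*}
By approximation, the resulting inequality holds for our Lipschitz $\zeta$. We have $|\nabla\zeta|\leq T^{-1/2}(\zeta+e^{-\log^2T})\one_{B_\lambda}$ and $|\partial_{d+1}\varphi|\leq\eps\|\psi'\|_\infty\zeta$. Hence, for large $T$,
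\begin{equation}\label{eq:J}
J'\leq-\mathcal S+\frac6TJ+e^{-\log^2T}+o(1).
\end{equation}

\emph{Step 2 -- Spectral Gap:} Let $t\in\mathcal T$. A regular level set $\Sigma$ of $u^\eps(\cdot,t)$ is a horizontal slice of $M_t$, so $|\nabla^\Sigma f|\leq|\nabla^Mf|$. On vectors tangent to $\Sigma$, the two second fundamental forms are, up to sign, $\nabla^2u^\eps/|\nabla u^\eps|$ and $\nabla^2u^\eps/W$. Thus $|A_\Sigma||\nabla u^\eps|\leq|A|W$. We apply Lemma~\ref{lem:poincare} with $g=f^2$ and integrate over $s\in I$ by the coarea formula:
\[
\int f^2|\nabla u^\eps|\,dx\leq C\ell\int\big(f|\nabla^Mf|+|A|f^2\big)W\,dx\leq C\ell\,J^{1/2}\mathcal S^{1/2}.
\]
Since $W\leq|\nabla u^\eps|+\eps$, it follows that $J\leq C\ell^2\mathcal S+o(1)$.

\emph{Step 3 -- Conclusion:} Inserting this into~\eqref{eq:J} yields
\[
J'\leq\Big(\frac6T-\frac c{\ell^2}\one_{\mathcal T}\Big)J+e^{-\log^2T}+o(1).
\]
We always have $J\leq CT^{12}\lambda^d$, and $|\mathcal T|/\ell^2\geq c\log^2T$. For large $T$, Gr\"onwall's inequality therefore gives $J(T)\leq e^{-c\log^2T}+o(1)$.

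Let $\Psi'=\psi$ and $v^\eps:=\Psi(u^\eps(\cdot,T))$. On $B_\rho$ we have $\zeta\geq1/(2T)$, so $\int_{B_\rho}|\nabla v^\eps|^2\leq4T^2J(T)$. Also $|\nabla v^\eps|\leq T^6$. By Morrey's inequality with exponent $2d$,
\[
\osc_{B_\rho}v^\eps\leq C\rho^{1/2}\big(T^{12d}J(T)\big)^{1/(2d)} .
\]
Letting $\eps\downarrow0$, we find $\osc_{B_\rho}\Psi(u(\cdot,T))<1/(2T)$ for large $T$. If the range contained $I$, this oscillation would be at least $\int\psi\geq1/(2T)$.
\end{proof}

\section{Concentration of Crossing Levels}\label{sec:crossing}

We call a bounded random variable $X=X(\xi)$ \emph{stable} if, for every perturbation $\eta$, almost surely $|X(\xi+\eta)-X(\xi)|\leq L\|\eta\|$.

\begin{lemma}[Concentration]\label{lem:conc}
Let $X$ be stable and let $\Lambda\subset\Z^d$ have $N\geq2$ elements. Then $\overline X:=\frac1N\sum_{v\in\Lambda}X\circ\tau_v$ satisfies
\[
\PP\big(|\overline X-\E X|\geq\delta\big)\leq Ce^{-c\delta\sqrt{\log N}}\quad\text{for all }\delta>0,
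\]
with constants depending only on $L$.
\end{lemma}

\begin{proof}
\emph{Step 1 -- Influences:} The difference quotients of $X$ are bounded, so $X$ has weak derivatives $\nabla_kX=(\partial X/\partial\xi_{k,i})_i$. Testing with a countable dense set of perturbations gives $\sum_k|\nabla_kX|\leq L$ almost surely. The same bound holds for $\overline X$. In addition,
\[
\E|\nabla_k\overline X|\leq\frac1N\sum_{v\in\Lambda}\E|\nabla_{k-v}X|\leq\frac LN\quad\text{for every }k.
\]

\emph{Step 2 -- Variance:} For $a\in\R$ and $\sigma>0$ let $F:=\min\{(\overline X-a)_+,\sigma\}$ and $g_k:=|\nabla_kF|/L$. Then $0\leq g_k\leq1$, $\E g_k\leq1/N$, and $\sum_k\E g_k\leq\PP(\overline X>a)$. Let $P_\tau$ be the Ornstein--Uhlenbeck semigroup. The Hermite expansion gives
\[
\Var F=2\int_0^\infty e^{-2\tau}\sum_k\E|P_\tau\nabla_kF|^2\,d\tau .
\]
Nelson's theorem~\cite{Nelson} states that $\|P_\tau g\|_2\leq\|g\|_p$ for $p=1+e^{-2\tau}$. Since $2/p=1+\tanh\tau$ and $g_k^p\leq g_k$, we obtain
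\[
\E|P_\tau\nabla_kF|^2\leq L^2(\E g_k)^{1+\tanh\tau}\leq L^2N^{-\tanh\tau}\,\E g_k .
\]
Using $e^{-2\tau}\leq\tanh'\tau$, we conclude that $\Var F\leq2L^2\,\PP(\overline X>a)/\log N$.

\emph{Step 3 -- Tails:} If $a$ is at least a median of $\overline X$, then $\PP(F=0)\geq1/2$, so that $\Var F\geq\frac12\sigma^2\,\PP(\overline X\geq a+\sigma)$. With $\sigma^2=8L^2/\log N$ this yields
\[
\PP(\overline X\geq a+\sigma)\leq\tfrac12\PP(\overline X>a).
\]
Iterating, and doing the same for $-X$, we get exponential tails on the scale $\sigma$ around the median. In particular, the mean $\E\overline X=\E X$ is within $C\sigma$ of the median.
\end{proof}

\begin{proposition}[Levels of Straight Arcs]\label{prop:windows}
Let $u$ solve~\eqref{eq:mcf} starting from a cubic noise, and let $\ell=100r$ with an integer $r\geq2$. For every time $t$ and coordinate plane $\Pi$ there are deterministic numbers $m_1(t,\Pi),\dots,m_n(t,\Pi)$, $n\leq C$, which are continuous in $(t,\Pi)$, invariant under shifts of $\Pi$ by $\Z^d$, and have the following property.

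For every cube $Q$ and $\delta>0$ there is an event $\mathcal A(t,\Pi,Q)$, jointly measurable in $(t,\Pi,\xi)$ and of probability at most $Ce^{-c\delta\sqrt{\log r}}$, outside of which this holds: if $|u(\cdot,t)-s|\leq\delta$ on a straight arc in $\Pi$ that meets $Q$, then $|s-m_j(t,\Pi)|\leq2\delta$ for some $j$.
\end{proposition}

\begin{proof}
\emph{Step 1 -- Crossing Levels:} Identify $\Pi$ with $\R^2$ through its two free coordinates. Consider segments $S=[a,b]$ with $a,b\in\Z^2$ and $98r\leq|b-a|\leq102r$. A continuous path in $\Pi$ \emph{follows} $S$ if it stays within distance $3r$ of $S$, starts within $3r$ of $a$, and ends within $3r$ of $b$. Define
\[
X^+(S):=\sup_\Gamma\min_\Gamma u(\cdot,t),\qquad X^-(S):=\inf_\Gamma\max_\Gamma u(\cdot,t),
\]
where $\Gamma$ ranges over the paths following $S$. These are $1$-Lipschitz functions of $u(\cdot,t)$ in the supremum norm, so they are stable by (N2). Their means depend only on $b-a$, on $t$, and on $\Pi$ modulo $\Z^d$, and they are continuous in $(t,\Pi)$.

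\emph{Step 2 -- Symmetry:} We claim that
\begin{equation}\label{eq:order}
\E X^+(S)\leq\E X^-(S).
\end{equation}
Let $S'$ be the image of $S$ under a quarter turn about a point of $\Z^2$ within distance $1$ of the midpoint of $S$. Consider the square of side $20r$ centered at this midpoint and aligned with $S$. A path following $S$ joins two opposite sides within the square, and a path following $S'$ joins the other two. The paths therefore intersect, which gives $X^+(S)\leq X^-(S')$. The quarter turn extends to a symmetry of the noise that preserves $\Pi$. Hence $\E X^-(S')=\E X^-(S)$, and~\eqref{eq:order} follows.

\emph{Step 3 -- Conclusion:} Call $S$ coarse if $a,b\in r\Z^2$. For coarse segments, $b-a$ takes a bounded number of values. Let the $m_j$ be the corresponding values of $\E X^+(S)$. With $e=(1,0)$ put
\[
\overline X^\pm(S):=\frac1r\sum_{i=1}^rX^\pm(S+ie).
\]
Let $\mathcal A(t,\Pi,Q)$ be the event that $|\overline X^\pm(S)-\E X^\pm(S)|\geq\delta$ for one of the two signs and some coarse $S$ within distance $2\ell$ of $Q$. The number of such $S$ is bounded, so Lemma~\ref{lem:conc} gives the probability estimate.

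Let $\Gamma\colon[0,\ell]\to\Pi$ be a straight arc meeting $Q$, parametrized by arc length. Then
\[
|\Gamma(\sigma)-\Gamma(0)-\sigma\Gamma'(0)|\leq\ell/100=r\quad\text{for all }\sigma\in[0,\ell].
\]
Rounding $\Gamma(0)$ and $\Gamma(0)+\ell\,\Gamma'(0)$ to $r\Z^2$ produces a coarse $S$ within distance $2\ell$ of $Q$ such that $\Gamma$ follows $S+ie$ for all $1\leq i\leq r$. If $|u(\cdot,t)-s|\leq\delta$ on $\Gamma$, then $\overline X^+(S)\geq s-\delta$ and $\overline X^-(S)\leq s+\delta$. Outside $\mathcal A(t,\Pi,Q)$, we deduce with~\eqref{eq:order} that
\[
s-2\delta\leq\E X^+(S)\leq\E X^-(S)\leq s+2\delta.\qedhere
\]
\end{proof}

\section{Convergence to the Median -- Proof of Main Result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove~\eqref{eq:main} at $t=T$ with $C\delta$ in place of $\delta$ on the left, which suffices. By enlarging the constant, we may assume that $T$ is large and $(\log T)^{-1/2}\leq\delta\leq1$. We use the scales~\eqref{eq:scales}, for which $\log r\geq\frac14\log T$, and the intervals $I_i:=(i\delta,(i+1)\delta)$, $i\in\Z$.

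\emph{Step 1 -- Exceptional Intervals:} For each direction, consider the fraction of planes $\Pi$ in a period cell for which some $m_j(t,\Pi)$ is within $2\delta$ of $I_i$. Let $b_i(t)$ be the sum of these fractions over the directions. As $\ell$ is an integer, the fractions are the same among the planes that meet any given cube.

Each $m_j$ is within $2\delta$ of at most six intervals, so $\sum_ib_i(t)\leq C$. Call $I_i$ \emph{exceptional} if $\frac1T\int_0^Tb_i\,dt>\beta/8$. The number of exceptional intervals is bounded by a constant.

\emph{Step 2 -- The Good Event:} For each $Q\in\mathcal Q$ and each direction, consider the fraction of planes $\Pi$ meeting $Q$ for which $\mathcal A(t,\Pi,Q)$ occurs. Let $b(t)$ be the sum of all these fractions. By Proposition~\ref{prop:windows},
\[
\E\,b(t)\leq C(\log T)^{3d}e^{-c\delta\sqrt{\log T}} .
\]
Put $R:=T^{24}$. By Markov's inequality, \eqref{eq:lip} and Lemma~\ref{lem:conc}, the three conditions
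\begin{equation}\label{eq:good}
\frac1T\int_0^Tb\,dt\leq\frac\beta8,\qquad\Lip(u_0;B_{3R})\leq T^6,\qquad\Big|\frac1r\sum_{i=1}^ru(ie_1,T)\Big|\leq\delta
\end{equation}
hold outside an event of probability at most $C(\log T)^{3d}e^{-c\delta\sqrt{\log T}}$. For the last one we used $\E u(0,T)=0$, which follows from (N4).

\emph{Step 3 -- Argument for~\eqref{eq:main}:} Assume~\eqref{eq:good}. Let $w:=u_{[R]}$, and let $w^\eps$ be its approximation~\eqref{eq:eps}. By~\eqref{eq:trunc}, $|w-u|\leq C/T\leq\delta/2$ in $B_{2\lambda}\times[0,T]$. Hence $|w^\eps-u|\leq\delta$ there for all small $\eps$.

Let $I_i$ be non-exceptional. The set $\mathcal T:=\{t\in(0,T):b_i(t)+b(t)\leq\beta\}$ has measure at least $T/2$. Let $t\in\mathcal T$, $s\in I_i$ and $Q\in\mathcal Q$. Suppose that $\{w^\eps(\cdot,t)=s\}$ contains a straight arc that lies in a plane $\Pi$ and meets $Q$. This arc is contained in $B_{2\lambda}$, so $|u(\cdot,t)-s|\leq\delta$ on it. By Proposition~\ref{prop:windows}, either $\mathcal A(t,\Pi,Q)$ occurs, or some $m_j(t,\Pi)$ is within $2\delta$ of $I_i$. Such planes form a fraction at most $b(t)+b_i(t)\leq\beta$. Thus the level set is bent in $Q$.

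By Proposition~\ref{prop:decay}, the range of $w(\cdot,T)$ on $B_\rho$ does not contain $I_i$. This range is an interval, and it can contain only exceptional $I_i$, so its length is at most $C\delta$. Therefore $\osc_{B_\rho}u(\cdot,T)\leq C\delta$. Together with the last condition in~\eqref{eq:good}, this gives $\sup_{B_\rho}|u(\cdot,T)|\leq C\delta$.

\emph{Step 4 -- Argument for~\eqref{eq:as}:} Let $T_j:=2^j$, $\rho_j:=\sqrt{T_j}\log T_j$ and $\delta_j:=K\log j/\sqrt j$. For large $K$, the right-hand side of~\eqref{eq:main} at $(T_j,\delta_j)$ is summable in $j$. By the Borel--Cantelli lemma, almost surely $|u(\cdot,T_j)|\leq\delta_j$ in $B_{\rho_j}$ for all large $j$.

The function
\[
\overline u(x,t):=\min\Big\{1,\ \delta_j+\big(|x|^2+2(d-1)(t-T_j)-\rho_j^2+1\big)_+\Big\}
\]
describes shrinking spheres and is a Lipschitz solution of~\eqref{eq:mcf}. It satisfies $|u|\leq\overline u$ at time $T_j$, and by Lemma~\ref{lem:local} this persists for $t\geq T_j$. For large $j$ we have $\overline u=\delta_j$ whenever $T_j\leq t\leq T_{j+1}$ and $|x|\leq\sqrt t$. This proves~\eqref{eq:as}.
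\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:denoise}]
Fix $x$ and choose $v\in\Z^d$ with $|x/\kappa-v|\leq\sqrt d$. Put $T:=t_\kappa/\kappa^2\leq\kappa^{-1/2}$ and $R:=\kappa^{-9/10}$. The functions
\[
(y,t)\mapsto u_\kappa(\kappa(v+y),\kappa^2t)\qquad\text{and}\qquad(y,t)\mapsto g(x)+u(v+y,t)
\]
are bounded solutions whose initial data differ by at most $C\kappa R$ in $B_{3R}$, where $C$ now depends on $g$. By~\eqref{eq:lip}, with probability tending to one, the second datum is Lipschitz in $B_{3R}$ with constant $M:=\kappa^{-1/200}$. We divide by $1+\|g\|_\infty$ and apply Lemma~\ref{lem:local} in both directions with $\alpha:=\kappa^{1/100}$. At time $T$, the two solutions differ in $B_R$ by at most
\[
C\big(\kappa R+M\alpha+T\alpha^{-4/3}R^{-2/3}\big)\to0 .
\]
Finally, $\E|u(x/\kappa,T)|\to0$ uniformly in $x$, by~\eqref{eq:main} and (N1).
\end{proof}

\section{Median Filters with Fixed Stencil}\label{sec:filter}

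We have no analog of~\eqref{eq:formal} for the filters, and use a Liouville theorem instead. Write $G=G_h$ and $\med=\med_h$; constants may now depend on $h$. Let
\[
\mathcal K:=\{v\colon\R^d\to[-1,1]:\Lip v\leq L\},
\]
which is compact under locally uniform convergence.

The median is monotone and commutes with translations, with the addition of constants and with $v\mapsto-v$. It is therefore a contraction in the supremum norm and preserves $\mathcal K$, cf.~\cite[Section 7]{KL}. The continuous-time filter is an ODE with Lipschitz right-hand side in the space of bounded continuous functions. Its Euler steps are convex combinations of $\med$ and the identity, so it has the same properties. For both filters, $u(\cdot,t)$ thus lies in $\mathcal K$ and inherits (N1), (N2) and (N4).

A random field is called stationary if its law is invariant under $\Z^d$, and we write $\langle\,\cdot\,\rangle:=\E\int_{[0,1)^d}\cdot\;dx$. A stationary random measure on $\R^d\times\R^d$ gives the same expected mass to $[0,1)^d\times\R^d$ and to $\R^d\times[0,1)^d$. This allows us to exchange $x$ and $y$ below.

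\begin{lemma}[Liouville Theorem]\label{lem:liouville}
A stationary random $U\in\mathcal K$ with $\med U=U$ is almost surely a constant function.
\end{lemma}

\begin{proof}
\emph{Step 1 -- Differentiating the Equation:} Fix a realization and let $\Sigma_s:=\{U=s\}$. By the coarea formula and Lebesgue's differentiation theorem, the following holds for almost every $s$. The function $U$ is differentiable with $\nabla U\neq0$ at $\HH^{d-1}$-almost every point of $\Sigma_s$. With $\nu:=\nabla U/|\nabla U|$ we have $\nabla\one_{\{U>s\}}=\nu\,\HH^{d-1}\llcorner\Sigma_s$, and $\int_{\Sigma_s}e^{-|y|}\,d\HH^{d-1}<\infty$. Finally,
\begin{equation}\label{eq:leb}
\liminf_{s'\downarrow s}\frac1{s'-s}\int_{\{s<U<s'\}}\chi\,dy\geq\int_{\Sigma_s}\frac\chi{|\nabla U|}\,d\HH^{d-1}
\end{equation}
for all $\chi$ in a countable dense family of non-negative functions in $C_c(\R^d)$.

Fix such an $s$ and such a point $x\in\Sigma_s$. Put $\phi:=G*\one_{\{U>s\}}$, $x':=x+\sigma\nu(x)$ and $s':=U(x')=s+\sigma|\nabla U(x)|+o(\sigma)$. The equation $\med U=U$ implies $\phi(x)\leq\frac12\leq G*\one_{\{U\geq s'\}}(x')$. Hence
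\[
\phi(x')-\phi(x)\geq G*\one_{\{s<U<s'\}}(x').
\]
We divide by $\sigma\downarrow0$, approximate $G(x-\cdot)$ from below, and use~\eqref{eq:leb}:
\begin{equation}\label{eq:jacobi}
\int_{\Sigma_s}G(x-y)\frac{|\nabla U(x)|}{|\nabla U(y)|}\,d\HH^{d-1}(y)\leq\nu(x)\cdot\nabla\phi(x)=\int_{\Sigma_s}G(x-y)\,\nu(x)\cdot\nu(y)\,d\HH^{d-1}(y).
\end{equation}
The middle term is at most $C$.

\emph{Step 2 -- Symmetrization:} Define the symmetric and stationary random measure
\[
\pi:=G(x-y)\int_\R(\HH^{d-1}\llcorner\Sigma_s)\otimes(\HH^{d-1}\llcorner\Sigma_s)\,ds .
\]
Write $[F]:=\E\int_{[0,1)^d\times\R^d}F\,d\pi$ and $q:=|\nabla U(x)|/|\nabla U(y)|$. By~\eqref{eq:jacobi} and the coarea formula, $[q]\leq CL$. Exchanging $x$ and $y$ gives $[q]=\frac12[q+q^{-1}]\geq[1]$. So $[1]$ is finite, and~\eqref{eq:jacobi} yields $[\nu(x)\cdot\nu(y)]\geq[1]$.

Since $G>0$, it follows that almost surely, for almost every $s$, the normal $\nu$ is constant on $\Sigma_s$. Up to null sets, $\{U>s\}$ is then a half-space, empty, or all of $\R^d$. For every $R\in\N$ the coarea formula gives
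\[
R^d\langle|\nabla U|\rangle=\E\int_{[0,R)^d}|\nabla U|\,dx\leq CR^{d-1},
\]
and thus $\nabla U=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filter}]
For jointly stationary $v,w\in\mathcal K$ define
\[
\mathcal E(v,w):=\Big\langle\int G(x-y)|v(x)-w(y)|\,dy\Big\rangle,
\]
and put $\mathcal E(v):=\mathcal E(v,v)$ and $\mathcal D(v):=\mathcal E(v)-\mathcal E(\med v,v)\geq0$. Up to a factor, $\mathcal E(v)$ is the energy of~\cite{EO,KL} per unit volume. Both $\mathcal E(v)$ and $\mathcal D(v)$ are expectations of continuous functionals on $\mathcal K$.

\emph{Step 1 -- Dissipation:} With $\chi_s:=\one_{\{v>s\}}-\one_{\{w>s\}}$, the layer-cake formula gives
\[
2\mathcal E(v,w)-\mathcal E(v)-\mathcal E(w)=2\int_\R\big\langle|G_{h/2}*\chi_s|^2\big\rangle\,ds\geq0 .
\]
Taking $w=\med v$, we obtain $\mathcal E(\med v)\leq\mathcal E(v)-2\mathcal D(v)$ for the classical filter.

For the continuous-time filter, note that $H(x):=\int G(x-y)\sign(u(x)-u(y))\,dy$ is a subgradient of $s\mapsto\int G(x-y)|s-u(y)|\,dy$ at $s=u(x)$. So for almost every $t$,
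\[
\frac d{dt}\mathcal E(u)=\frac2h\big\langle H\,(\med u-u)\big\rangle\leq-\frac2h\mathcal D(u).
\]
In both cases $\mathcal E(u(\cdot,t))$ is non-increasing, and $\mathcal D(u(\cdot,t_j))\to0$ along some sequence $t_j\to\infty$.

\emph{Step 2 -- Local Flatness:} A subsequence of $u(\cdot,t_j)$ converges in law to a stationary $U\in\mathcal K$ with $\mathcal D(U)=0$, that is, $\med U=U$. By Lemma~\ref{lem:liouville}, $\mathcal E(U)=0$, and by monotonicity $\mathcal E(u(\cdot,t))\to0$ as $t\to\infty$. Every limit law of $u(\cdot,t)$ is thus supported on constant functions. Hence $\E\osc_{B_R}u(\cdot,t)\to0$ for every $R$.

\emph{Step 3 -- Conclusion:} The variable $u(0,t)$ is stable and has mean zero. We apply Lemma~\ref{lem:conc} with $\Lambda=\Z^d\cap B_{R'}$, where $R'\geq\max\{R,2\}$, and obtain
\[
\E\sup_{B_R}|u(\cdot,t)|\leq\E\osc_{B_{R'}}u(\cdot,t)+\frac C{\sqrt{\log R'}} .
\]
Now let first $t\to\infty$ and then $R'\to\infty$.
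\end{proof}

\section{Examples of Initial Conditions}\label{sec:initial}

We close by checking Definition~\ref{def:noise} for two standard models.

\begin{lemma}
The following fields are cubic noises, and the first one is Lipschitz with a deterministic constant.
\begin{itemize}
\item[(a)] $u_0=\sum_kb(\xi_{k,1})\,q(\cdot-k)$, where $q(x)=\prod_j(1-|x_j|)_+$ and $b\colon\R\to[-1,1]$ is odd and Lipschitz.
\item[(b)] $u_0=\tanh(q*\mathsf w)$, where $\mathsf w$ is white noise and $q$ is a radial Schwartz function.
\end{itemize}
\end{lemma}

For $b(s)=2\PP(\xi_{0,1}\leq s)-1$, the pixel values in (a) are independent and uniform on $[-1,1]$. For Gaussian $q$, the field $q*\mathsf w$ in (b) is the Bargmann--Fock field, up to scaling.

\begin{proof}
In (a), the translates of $q$ form a Lipschitz partition of unity with the symmetries of the cube, and all claims follow.

For (b), let $(\omega_i)$ be an orthonormal basis of $L^2([0,1)^d)$ and represent white noise as $\mathsf w=\sum_{k,i}\xi_{k,i}\,\omega_i(\cdot-k)$. Then $q*\mathsf w$ is a smooth, centered and isotropic Gaussian field satisfying (N1). This gives (N4) and the cubic symmetry, and (N3) follows from Fernique's theorem. A perturbation $\eta$ changes $q*\mathsf w(x)$ by at most
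\[
\|\eta\|\sum_k\|q(x-\cdot)\|_{L^2(k+[0,1)^d)}\leq L\|\eta\| .
\]
Since $\tanh$ is $1$-Lipschitz, (N2) follows.
\end{proof}

\section*{AI-Declaration}
This paper, including its proofs, was written by an AI system.

\end{document}
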